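\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cc}[1]{\mathcal{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cut}{\mathsf{Cut}}
\newcommand{\MI}{\mathbf{I}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\cx}{cx}
\DeclareMathOperator{\Dom}{Dom}

\title[The optimal exponent]{The Yomdin-Gromov Lemma and cell decomposition with the optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $q$ functions from a definable family, restricted to a definable set of dimension $\mu$, admit a common $C^r$ parametrization by $O(q^{\mu+\eps})$ charts. This holds in every o-minimal expansion of the real field, and the exponent $\mu$ cannot be lowered.

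The main step is the corresponding statement for cells: $q$ sets from a definable family in $\R^\ell$ admit a compatible decomposition into $O(q^{\ell+\eps})$ cells of bounded complexity. Up to the $\eps$, this solves the decomposition problem of Chazelle, Edelsbrunner, Guibas and Sharir, in o-minimal generality. We deduce a cutting lemma, an incidence bound and a bound for overlays of lower envelopes in all dimensions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Yomdin-Gromov Lemma for many functions}
Let $I=(0,1)$ and fix an o-minimal expansion of the real field, see \cite{vdD}. We write $O_a(1)$ for a quantity bounded in terms of $a$, and $\poly_a(b)$ for a quantity bounded by a polynomial in $b$ that depends only on $a$.

\begin{defn}
A \emph{basic cell} is a product of $\ell$ factors, each equal to $I$ or $\{0\}$. A map $\phi$ on a basic cell is an \emph{$r$-map} if it is $C^r$ and its coordinates satisfy $|\partial^\gamma\phi_i|\le\gamma!$ for $|\gamma|\le r$. A map to $\R^\ell$ is \emph{cellular} if it is continuous and each $\phi_i$ depends only on $x_1,\dots,x_i$ and increases strictly with $x_i$.

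Let $X\subset I^\ell$ and $f_1,\dots,f_q:I^\ell\to I$. An \emph{$r$-parametrization} of $(X;f_1,\dots,f_q)$ is a finite collection of definable cellular $r$-maps $\phi$ from basic cells to $X$, whose images cover $X$, such that every $f_i\circ\phi$ is an $r$-map. Its \emph{size} is the number of maps.
\end{defn}

Parametrizations with bounded derivatives were introduced by Yomdin \cite{Yom} and Gromov \cite{Gro} for semialgebraic sets, and carried over to definable sets by Pila and Wilkie \cite{PW}. The cellular form is due to Binyamini and Novikov.

\begin{thm}[\cite{BN21}, Theorem 19]\label{thm:BN}
Fix $r$ and $q$. If $X$ and $f_1,\dots,f_q$ range over fixed definable families, then $(X;f_1,\dots,f_q)$ has an $r$-parametrization of uniformly bounded size.
\end{thm}

In a sharply o-minimal structure \cite{BNZ} every definable set has a \emph{format} $\cc F$ and a \emph{degree} $D$. We always assume that such a structure has sharp cell decomposition; this can be arranged by changing the filtration \cite{BNZ}. Novikov and Zack showed that the size then grows polynomially with the number of functions.

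\begin{thm}[\cite{NZ}, Theorem 1.11]\label{thm:NZ}
In a sharply o-minimal structure, let $X,f_1,\dots,f_q$ have format $\cc F$ and degree $D$. Then $(X;f_1,\dots,f_q)$ has an $r$-parametrization of size $\poly_{\cc F,r}(D,q)$, by maps of format $O_{\cc F,r}(1)$ and degree $\poly_{\cc F,r}(D)$.
\end{thm}

The exponent of $q$ in this theorem is unspecified, and may depend on $\cc F$ and $r$. For work on the dependence on $r$ and on point counting, see \cite{BN19,Wil,BCN,Car}. Our purpose is to determine the exponent of $q$.

\begin{ex}\label{ex:lower}
Let $X=I^\mu$. For each coordinate take $m$ step functions of that coordinate, with distinct jumps. A chart on which all these $q=\mu m$ functions are continuous meets at most one of the $(m+1)^\mu$ open boxes of the resulting grid. So the size is at least $(q/\mu)^\mu$.
\end{ex}

\subsection{Cells and the decomposition problem}
A cell is \emph{compatible} with a set if it lies in the set or in its complement. The parametrizations of \cite{NZ} are cylindrical, and cylindrical decompositions are too large for our purpose. Already for $q$ generic lines in the plane, a compatible cylindrical decomposition has at least $q-1$ cells over each of the $\binom q2$ abscissas of crossing points.

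If cylindricity is dropped, one arrives at a well-known question of combinatorial geometry. An arrangement of $q$ algebraic hypersurfaces of bounded degree in $\R^\ell$ has $O(q^\ell)$ faces, but a single face may be very complicated. The \emph{decomposition problem} asks whether about $q^\ell$ compatible cells \emph{of bounded complexity} suffice; see \cite{CEGS,AMS}. The vertical decomposition of Chazelle, Edelsbrunner, Guibas and Sharir \cite{CEGS} gives $O(q^{2\ell-3+\eps})$ cells for $\ell\ge3$. Koltun \cite{Kol} improved this to $O(q^{2\ell-4+\eps})$ for $\ell\ge4$, which leaves a gap for all $\ell\ge5$. For definable families, Basu \cite{Basu} obtained a bound of the form $q^{2^{O(\ell)}}$. Chernikov, Galvin and Starchenko \cite{CGS} obtained $O(q^2)$ in the plane, and Anderson \cite{And} obtained $O(q^{2\ell-2})$ for $\ell\ge2$. These are the best bounds known to us.

In the semialgebraic case the problem can often be bypassed by polynomial partitioning. Iterating Guth's theorem \cite{Guth}, as in \cite{AAEZ}, gives a hierarchy of $O(q^{\ell+\eps})$ regions bounded by auxiliary hypersurfaces whose degree grows as $\eps\to0$. This is the closest precedent for our exponent. It relies on B\'ezout-type bounds, which fail for general definable sets \cite{BLN}.

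\subsection{The Main Results}

\begin{thm}\label{thm:cells}
For every definable family $\cc X$ of subsets of $\R^\ell$ there is a definable family $\cc C$ of cells with the following property. For every $\eps>0$ there is a constant $C$ such that, whenever $X,X_1,\dots,X_q\in\cc X$ and $\dim X=\mu$, the set $X$ is a disjoint union of at most $Cq^{\mu+\eps}$ cells from $\cc C$, each compatible with $X_1,\dots,X_q$.
\end{thm}

The family $\cc C$ does not depend on $\eps$. In fact each cell is defined from the parameters of $X$ and of fewer than $2^{\ell+1}$ of the $X_i$.

\begin{thm}\label{thm:param}
Fix $r\in\mathbb N$, $\eps>0$, a definable family of subsets of $I^\ell$ and a definable family of functions $I^\ell\to I$. There is a constant $C$ such that, whenever $X$ and $f_1,\dots,f_q$ belong to these families and $\dim X=\mu$, the tuple $(X;f_1,\dots,f_q)$ has an $r$-parametrization of size at most $Cq^{\mu+\eps}$.
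\end{thm}

The grid of Example \ref{ex:lower} shows that the exponent $\mu$ is optimal in both theorems. They have the following sharp counterpart. An \emph{$(\cc F,D)$-family} is a family whose total space has format $\cc F$ and degree $D$.

\begin{thm}\label{thm:sharp}
In a sharply o-minimal structure, Theorems \ref{thm:cells} and \ref{thm:param} hold for arbitrary $X,X_i,f_i$ of format $\cc F$ and degree $D$, in the following form.
\begin{enumerate}
\item The cells have format $O_{\cc F}(1)$ and degree $\poly_{\cc F}(D)$, and $C=O_{\cc F,D,\eps}(1)$. If the $X_i$ belong to one $(\cc F,D)$-family, then $C=\poly_{\cc F,\eps}(D)$.
\item The maps have format $O_{\cc F,r}(1)$ and degree $\poly_{\cc F,r}(D)$, and $C=O_{\cc F,D,r,\eps}(1)$. If the $f_i$ belong to one $(\cc F,D)$-family, then $C=\poly_{\cc F,r,\eps}(D)$.
\end{enumerate}
\end{thm}

\begin{rem}
We do not know whether the $\eps$ can be removed, or whether $C$ is polynomial in $D$ without the assumption of a common family. Our constants grow very quickly as $\eps\to0$. The cells need not form a cell complex, and we make no claim about the size of the vertical decomposition itself.
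\end{rem}

\subsection{Applications of the Main Results}
The first consequence is a cutting lemma, which for $\ell=2$ holds without $\eps$ by \cite{CGS}. In the corollaries the implied constants depend on $\eps>0$ and on the fixed data.

\begin{cor}\label{cor:cutting}
Fix a definable family of subsets of $\R^\ell$. For any members $X_1,\dots,X_q$ and any $s\ge1$, the space $\R^\ell$ is a disjoint union of $O(s^{\ell+\eps})$ cells from a fixed definable family, each compatible with all but at most $q/s$ of the $X_i$.
\end{cor}

The next bound was proved for semialgebraic relations by Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ}. For definable relations it was known in the planar case \cite{BR,CGS}, and with weaker exponents in general \cite{And}.

\begin{cor}\label{cor:incidence}
Fix $u\in\mathbb N$ and a definable set $E\subset\R^{d_1}\times\R^{d_2}$ with $d_1,d_2\ge2$. Let $P_1\subset\R^{d_1}$ and $P_2\subset\R^{d_2}$ have $m$ and $n$ points. If the bipartite graph $E\cap(P_1\times P_2)$ contains no $K_{u,u}$, then its number of edges is
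\[
O\Big(m^{\frac{d_2(d_1-1)}{d_1d_2-1}+\eps}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n\Big).
\]
\end{cor}

The lower envelope of $q$ semialgebraic functions of $\ell$ variables has complexity $O(q^{\ell+\eps})$, by Halperin and Sharir \cite{HS,Sha}. The same bound has been conjectured for the overlay of several envelopes, and was proved for $\ell=2$ in \cite{ASS} and for $\ell=3$ in \cite{KS}. We obtain it for all $\ell$.

\begin{cor}\label{cor:overlay}
Fix $s,u\in\mathbb N$ and a definable family of functions $\R^\ell\to\R$. Divide $q$ of its members into $s$ collections, and assume general position in the sense that no $u+1$ functions of one collection agree at a point. Then $\R^\ell$ is a disjoint union of $O(q^{\ell+\eps})$ cells from a fixed definable family, such that on each cell the set of functions attaining each of the $s$ lower envelopes is constant.
\end{cor}

\subsection{Structure of this paper}
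A random sample of $m$ of the given sets divides $\R^\ell$ into $O(m^\ell)$ classes, and any two points of one class are separated by roughly a $1/m$ fraction of the sets at most. The difficulty is that the class as a whole may still be cut by almost all of the sets, each removing a different small cap.

Two arguments overcome this. Extremely small caps are controlled by comparing pairs of sets, which eliminates a variable (Lemma \ref{lem:contact}). Caps of intermediate size are avoided by passing to a suitable range of scales, which is found by an entropy argument. The costs of these steps must not multiply, so the induction carries along a \emph{chain} of partitions, and classes are counted only once, at the bottom of the induction.

Section 2 contains two combinatorial lemmas. Section 3 introduces scaffolds, which record what we need from o-minimality, and states the inductive assertion $\Cut_j(\alpha)$. Sections 4 and 5 contain the two induction steps. Section 6 deduces the main results, and Section 7 the applications.

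Several of our tools are borrowed. Random sampling comes from \cite{Cla,HW}, reweighting from \cite{CW}, and the step of Section 4 is the one used in vertical decomposition \cite{CEGS}. Lemma \ref{lem:atoms} follows the argument of \cite{JL}; see also \cite{Basu}. Pigeonholing entropy over scales is familiar from \cite{Tao,Hoc}. Replacing many vectors by a basis of maximal volume is Auerbach's device, and our use of it is in the spirit of the coresets of \cite{AHV}.

\section{Preliminary results}

\subsection{Conventions}
A set $a$ \emph{splits} a set $Y$ if $Y$ meets both $a$ and its complement. It \emph{separates} $x$ and $y$ if it splits $\{x,y\}$. The \emph{atoms} of a collection of sets are the classes of points not separated by any member. The \emph{traces} of a collection on a finite set are the intersections of its members with that set. We write $|\nu|$ for the mass of a measure, and $[M]=\{1,\dots,M\}$.

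Besides Theorem \ref{thm:NZ}, we use two properties of sharply o-minimal structures \cite{BNZ}. First, a fixed first-order formula applied to sets of format $\cc F$ and degree $D$ defines a set of format $O_{\cc F}(1)$ and degree $\poly_{\cc F}(D)$. Second, a set of format $\cc F$ and degree $D$ is a disjoint union of $\poly_{\cc F}(D)$ cells of format $O_{\cc F}(1)$ and degree $\poly_{\cc F}(D)$.

\subsection{Sampling}

\begin{lem}\label{lem:sample}
Let $\nu$ be a probability measure on a finite set $A$, let $\cc E$ be a nonempty collection of subsets of $A$, and let $\tau\ge1$. There is $\cc R\subset A$ which meets every $E\in\cc E$ with $\nu(E)\ge1/\tau$, and satisfies
\[
|\cc R\cap E|\le4\ln(4|\cc E|)\,(1+\tau\nu(E))\qquad\text{for all }E\in\cc E.
\]
\end{lem}

\begin{proof}
Take $n=\lceil\tau\ln(4|\cc E|)\rceil$ independent samples. A set of measure at least $1/\tau$ is missed with probability at most $1/(4|\cc E|)$. The number $\xi$ of samples in $E$ satisfies $\mathbb E\,e^\xi\le e^{2n\nu(E)}$, so it exceeds $2n\nu(E)+\ln(4|\cc E|)$ with probability at most $1/(4|\cc E|)$. Now take a union bound.
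\end{proof}

\subsection{Signatures}

\begin{lem}\label{lem:signature}
Let $t,p,M\in\mathbb N$ and $\Lambda,k\ge1$, and let $\nu$ be a probability measure on a finite set $A$. Suppose we are given nonempty sets $T(a)\subset[M]$ for $a\in A$, and sets $\Gamma(a;\mathbf b)\subset[M]$ for $a\in A$, $\mathbf b\in A^t$. Assume that $\Gamma$ is symmetric in the entries of $\mathbf b$, takes at most $\Lambda M^k$ values, and satisfies
\begin{equation}\label{eq:exchange}
\bigcup_{m=0}^t\Gamma\big(a_m;(a_{m'})_{m'\ne m}\big)=[M]\qquad\text{for all }a_0,\dots,a_t\in A.
\end{equation}
Put $G=2^{t+2}(\Lambda M^k)^{1/p}$. Then the pairs $(a,\mathbf b)$ with $|\Gamma(a;\mathbf b)\cap T(a)|>|T(a)|/G$ have $\nu^{t+1}$-measure at least $M^{-pt(t+1)}/(t+1)$.
\end{lem}

\begin{proof}
Call a value of $\Gamma$ \emph{small for $a$} if it contains at most $|T(a)|/G$ elements of $T(a)$. A random sequence of $p(t+1)$ elements of $T(a)$ has at least $p$ entries in a given small value with probability at most $2^{p(t+1)}G^{-p}<1/(\Lambda M^k)$. Hence some such sequence has fewer than $p$ entries in every value that is small for $a$. Fix one, and call it the signature of $a$.

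There are at most $M^{p(t+1)}$ signatures. By H\"older's inequality, independent elements $a_0,\dots,a_t$ have a common signature with probability at least $M^{-pt(t+1)}$. In that event one of the sets in \eqref{eq:exchange} contains at least $p$ entries of the signature, and so is not small for the corresponding $a_m$. The lemma follows by symmetry in $m$.
\end{proof}

\section{Scaffolds}

\subsection{Half-spaces and scaffolds}
Let $1\le j\le\ell$. A \emph{half-space of level $j$} is a set $a\subset\R^\ell$ such that membership of $x$ depends only on $x_1,\dots,x_j$, and persists when $x_j$ increases. A typical example is $\{x_j>f(x_1,\dots,x_{j-1})\}$. Its fibre over $x\in\R^\ell$ is
\[
a(x)=\{y\in\R:(x_1,\dots,x_{j-1},y,0,\dots,0)\in a\}.
\]
For half-spaces $a,b$ of level $j$ put $[a\le b]=\{x:a(x)\subset b(x)\}$. Membership in this set depends only on $x_1,\dots,x_{j-1}$. Since any two fibres are nested,
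\begin{equation}\label{eq:order}
[a\le b]\cup[b\le a]=\R^\ell,\qquad a\cap[a\le b]\subset b.
\end{equation}

\begin{defn}
Let $\Lambda\ge2$ and $k\in\mathbb N$. A \emph{$(\Lambda,k)$-scaffold} is a disjoint union $\cc H=\cc H_0\sqcup\dots\sqcup\cc H_\ell$. Here $\cc H_0=\{\emptyset,\R^\ell\}$, and for $j\ge1$ the collection $\cc H_j$ consists of half-spaces of level $j$ and includes $\emptyset$ and $\R^\ell$. We require:
\begin{enumerate}
\item[(S1)] For $j\ge1$ and $a,b\in\cc H_j$, the set $[a\le b]$ is a Boolean combination of at most $\Lambda$ members of $\cc H_{j-1}$, called its \emph{constituents}.
\item[(S2)] The members of $\cc H$ and the sets $[a\le b]$ have at most $\Lambda M^k$ traces on any set of $M\ge1$ points.
\item[(S3)] $|\cc H|\le2^\Lambda$.
\end{enumerate}
A \emph{region} is a union of atoms of $\cc H$. Its \emph{complexity} $\cx Y$ is the least number of members of $\cc H$ of which it is a Boolean combination. A \emph{prism} is a nonempty set $\bigcap_{j=1}^\ell(a_j\setminus b_j)$ with $a_j,b_j\in\cc H_j$.
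\end{defn}

A scaffold remains one when $\Lambda$ is increased. We write $\xi\lesssim\xi'$ for $\xi\le\Lambda^C\xi'$. The exponent $C$ may depend on $\ell$, $k$ and fixed parameters such as $\alpha,\eps,t$, but not on $\Lambda$ or on the scaffold. Since $\Lambda\ge2$, this notation absorbs constant factors.

\subsection{Atoms and prisms}

\begin{lem}\label{lem:atoms}
Any $m\ge1$ members of $\cc H$ have at most $\Lambda^{O_\ell(1)}m^\ell$ atoms. Only \textup{(S1)} is needed for this.
\end{lem}

\begin{proof}
Let $\pi_j(m)$ be the largest number of atoms of a collection $\cc R$ of at most $m$ members of levels $\le j$. Thus $\pi_0=1$. Given $x$, consider the level $j$ members of $\cc R\cup\{\R^\ell\}$ that contain $x$, and let $a$ be one with the smallest fibre over $x$. For $b\in\cc R$ of level $j$ we have $x\in b$ if and only if $x\in[a\le b]$. So the atom of $x$ is determined by $a$ and by the atom of $x$ for a collection, depending only on $a$, of at most $\Lambda m$ members of lower levels. Hence $\pi_j(m)\le2m\,\pi_{j-1}(\Lambda m)$.
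\end{proof}

\begin{lem}\label{lem:prisms}
There is a constant $c_\ell$ such that, for any $m\ge1$ members of $\cc H$, the space $\R^\ell$ is a disjoint union of at most $(\Lambda m)^{c_\ell}$ prisms split by none of them.
\end{lem}

\begin{proof}
We use induction on the highest level $j$ that occurs, constructing prisms whose factors of level $>j$ equal $\R^\ell\setminus\emptyset$. Add $\emptyset$ and $\R^\ell$ to the given members of level $j$. Apply the induction hypothesis to the given members of lower level, together with the constituents of $[a\le b]$ for all given $a,b$ of level $j$. On each resulting prism $\Delta$, the sets $a\cap\Delta$ of level $j$ are linearly ordered by inclusion, by \eqref{eq:order}. Their nonempty consecutive differences are the required prisms.
\end{proof}

\subsection{Definable scaffolds}

\begin{lem}\label{lem:definable}
Let $\cc Y$ be a collection of $q$ definable subsets of $\R^\ell$. In each case below there is a $(\Lambda,k)$-scaffold with $\Lambda=\Lambda_0\log_2(2q)$, such that every member of $\cc Y$ is a Boolean combination of at most $\Lambda$ members of $\cc H_\ell$, and $\cc Y$ has at most $\Lambda M^k$ traces on any $M$ points.
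\begin{enumerate}
\item $\cc Y$ is contained in a fixed definable family. Then $\Lambda_0$, $k$ and a definable family containing all prisms depend only on that family.
\item The structure is sharply o-minimal and the members of $\cc Y$ have format $\cc F$ and degree $D$. Then $\Lambda_0=\poly_{\cc F}(D)$, $k=O_{\cc F,D}(1)$, and the prisms have format $O_{\cc F}(1)$ and degree $\poly_{\cc F}(D)$.
\item As in \textup{(2)}, with $\cc Y$ contained in one $(\cc F,D)$-family. Then moreover $k=O_{\cc F}(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a cell $Z\subset\R^j$, let $Z^+$ be the set of points lying on or vertically above $Z$. The cylinders over $Z^+$ and $Z^+\setminus Z$ are half-spaces of level $j$, and their difference is the cylinder over $Z$.

Decompose each member of $\cc Y$ separately into cells, and let $\cc H_\ell$ consist of the resulting half-spaces together with $\emptyset$ and $\R^\ell$. Given $\cc H_j$ with $j\ge2$, view the sets $[a\le b]$ as subsets of $\R^{j-1}$, and obtain $\cc H_{j-1}$ from them in the same way. In cases (1) and (3) we decompose the total spaces of the families, with the parameters as first coordinates, and take fibres. Then all sets that occur belong to at most $\Lambda_0$ definable families, which in case (3) have format $O_{\cc F}(1)$ and degree $\poly_{\cc F}(D)$.

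For suitable $\Lambda_0$ this gives (S1) with $\Lambda_0$ in place of $\Lambda$, and the assertions on prisms. Since $|\cc H|\le(\Lambda_0q)^{O_\ell(1)}$, it also gives (S3) after enlarging $\Lambda_0$. By Lemma \ref{lem:atoms} we obtain:
\begin{equation}\label{eq:density}
\text{any $m$ members of $\cc Y$ have at most $\Lambda_0^{O_\ell(1)}m^\ell$ atoms.}
\end{equation}

It remains to bound traces. Let $\{Y_\lambda\}$ be a family with parameters in $\R^n$. Its traces on $\{y_1,\dots,y_M\}$ correspond to atoms of the $M$ sets $\{\lambda:y_i\in Y_\lambda\}$. Applying \eqref{eq:density} in $\R^n$ and enlarging $\Lambda_0$ settles cases (1) and (3).

In case (2), all sets in question have format and degree bounded in terms of $\cc F,D$. By \eqref{eq:density} there is $m=O_{\cc F,D}(1)$ such that no $m$ of them have $2^m$ atoms. Hence they shatter no set of $2^m$ points, and the Sauer-Shelah lemma gives the bound with $k=2^{m+1}$.
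\end{proof}

\subsection{The contact lemma}
When a level $j$ is fixed, $\Sp Y$ denotes the set of members of $\cc H_j$ that split $Y$. A measure $\nu$ on $\cc H_j$ defines a pseudometric $d(x,y)=\nu(\Sp\{x,y\})$ on $\R^\ell$. A tiny neighborhood of a set may be split by many more half-spaces than the set itself. The next lemma shows that this rarely happens along a list of sets that is well separated at level $j-1$.

\begin{lem}\label{lem:contact}
Let $j\ge1$, let $\nu$ be a finite measure on $\cc H_j$, and let $Y_i,Y_i^*\subset\R^\ell$ be nonempty for $i\in[M]$. Let $L\ge1$ and $\beta\ge0$, and assume:
\begin{enumerate}
\item every set $[a\le b]$ with $a,b\in\cc H_j$ splits at most $L$ of the $Y_i$;
\item for every $i$ and every $y\in Y_i$ there is $y^*\in Y_i^*$ with $d(y,y^*)\le\beta$.
\end{enumerate}
Then for every $p\in\mathbb N$, with $G=8(\Lambda M^k)^{1/p}$,
\[
\sum_i\nu(\Sp Y_i)\le5G\Big(L|\nu|+\sum_i\nu(\Sp Y_i^*)\Big)+5\Lambda M^{k+2p+3}\beta.
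\]
\end{lem}

\begin{proof}
Fix points $y_i\in Y_i$. Discard the half-spaces that separate some $y_i$ from $y_i^*$; they have measure at most $M\beta$. For a remaining $a$, let $\sigma(a)$ be the number of $i$ such that $a$ splits $Y_i^*$. Divide the indices $i$ for which $a$ splits $Y_i$ but not $Y_i^*$ into two sets: $T(a)$, where $y_i\notin a$, and $T'(a)$, where $y_i\in a$.

Call $a$ \emph{heavy} if $|T(a)|\ge2G(L+\sigma(a))$. Sort the heavy half-spaces by their trace on $\{y_1,\dots,y_M\}$ and by the value of $\lfloor\log_2|T(a)|\rfloor$. There are at most $\Lambda M^{k+1}$ classes. Let $A$ be a class of positive measure, and for $a,b\in A$ put
\[
\Gamma(a;b)=\{i:y_i\in[a\le b]\}.
\]
By \eqref{eq:order} and (S2), Lemma \ref{lem:signature} applies with $t=1$.

For $i\in T(a)$ choose $w_{a,i}\in Y_i\cap a$. Call $b$ \emph{generic for $a$} if it separates no $w_{a,i}$ from $w_{a,i}^*$. For fixed $a$, the non-generic $b$ have measure at most $M\beta$.

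Let $b\in A$ be generic for $a\in A$, and let $i\in T(a)$ be such that $b$ does not split $Y_i^*$. Since $a$ and $b$ have the same trace, $y_i\notin b$. It follows in turn that $y_i^*\notin b$, that $w_{a,i}^*\notin b$, and that $w_{a,i}\notin b$. By \eqref{eq:order}, $w_{a,i}\notin[a\le b]$. If in addition $i\in\Gamma(a;b)$, then $[a\le b]$ splits $Y_i$. Therefore
\[
|\Gamma(a;b)\cap T(a)|\le L+\sigma(b)\le\frac{|T(b)|}{2G}<\frac{|T(a)|}G.
\]
So all the pairs provided by Lemma \ref{lem:signature}, for the normalized restriction of $\nu$ to $A$, are non-generic. This gives $\frac12M^{-2p}\le M\beta/\nu(A)$. Summing over the classes, the heavy half-spaces have measure at most $2\Lambda M^{k+2p+2}\beta$.

The same bound holds with $T'$ in place of $T$. In that case one takes $w_{a,i}\in Y_i\setminus a$, finds $w_{a,i}\in b$, and uses $[b\le a]$ in place of $[a\le b]$. Thus, outside a set of measure $5\Lambda M^{k+2p+2}\beta$, a half-space $a$ splits at most $\sigma(a)+4G(L+\sigma(a))$ of the $Y_i$. Every half-space splits at most $M$ of them. Integrating over $a$ finishes the proof.
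\end{proof}

\subsection{Chains and the main result reformulated}
Fix a set $\Pi\subset\R^\ell$ consisting of one point from each atom of $\cc H$. By Lemma \ref{lem:atoms} and (S3) we have $\ln|\Pi|\lesssim1$.

\begin{defn}
A \emph{$\Lambda$-chain} of length $S\in\mathbb Z_{\ge0}$ on a nonempty set $P\subset\Pi$ is a sequence of partitions $\cc T_0=\{P\},\cc T_1,\dots,\cc T_S$ of $P$, each refining the previous one, with the following property. For all $s\le s'$ and $T\in\cc T_s$ there is $\cc R\subset\cc H$ with $|\cc R|\le\Lambda2^{s'-s}$, such that any two points of $T$ in different parts of $\cc T_{s'}$ are separated by a member of $\cc R$.
\end{defn}

The members of $\cc R$ may have any level. The \emph{trivial chain} has $\cc T_s=\{P\}$ for all $s$. On a nonempty subset of a part of $\cc T_s$, the partitions $\cc T_s,\dots,\cc T_{s'}$ induce a $\Lambda$-chain of length $s'-s$.

Fix $\ell$ and $k$. For $0\le j\le\ell$ and $\alpha>0$ we consider the following assertion.

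\medskip
\noindent$\Cut_j(\alpha)$: \emph{There is a constant $C$ with the following property. Let $\Lambda\ge2$, let $\cc H$ be a $(\Lambda,k)$-scaffold, let $\cc T$ be a $\Lambda$-chain of length $S$ on $P$, and let $\nu$ be a finite measure on $\cc H_j$. Then there are a subset $V$ of a part of $\cc T_S$ and a region $\widehat V\supset V$ such that}
\[
|V|\ge\Lambda^{-C}2^{-\alpha S}|P|,\qquad\cx\widehat V\le\Lambda^C2^S,\qquad\nu(\Sp\widehat V)\le\Lambda^C2^{-S}|\nu|.
\]
We call $\widehat V$ the \emph{hull} of $V$. The main result in terms of scaffolds is the following.

\begin{thm}\label{thm:cut}
$\Cut_j(\alpha)$ holds for all $0\le j\le\ell$ and all $\alpha>\ell$.
\end{thm}

Note that $\Cut_0(\ell)$ holds. Indeed, $\cc T_S$ has $\lesssim2^{\ell S}$ parts by Lemma \ref{lem:atoms}, and the members of $\cc H_0$ split nothing. So we can take the largest part, with hull $\R^\ell$.

We record two consequences of $\Cut_j(\alpha)$.

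\begin{lem}\label{lem:continue}
Assume $\Cut_j(\alpha)$, and let $\cc T,\nu$ be as above. Let $s\le s'\le S$, let $U$ be a subset of a part of $\cc T_s$, and let $\widehat U\supset U$ be a region. Then $U$ is a disjoint union of $\lesssim2^{\alpha(s'-s)}$ sets $V$, each lying in a part of $\cc T_{s'}$ and in a region $\widehat V$ with
\[
\cx\widehat V\lesssim\cx\widehat U+2^{s'-s},\qquad\nu(\Sp\widehat V)\lesssim2^{s-s'}\nu(\Sp\widehat U).
\]
\end{lem}

\begin{proof}
Apply $\Cut_j(\alpha)$ to the induced chain on $U$ and the restriction of $\nu$ to $\Sp\widehat U$, and intersect the resulting hull with $\widehat U$. Remove the set $V$ obtained and repeat. Each step removes a fraction $\gtrsim2^{-\alpha(s'-s)}$ of the remaining points, and $\ln|\Pi|\lesssim1$.
\end{proof}

\begin{lem}\label{lem:reweight}
Assume $\Cut_j(\alpha)$. There is a constant $C_0\ge1$ with the following property. Let $\cc T$ be a $\Lambda$-chain of length $S$ on $P$, and put $M=2^S$. Then there are sets $V_1,\dots,V_M$, each in a part of $\cc T_S$, and regions $\widehat V_n\supset V_n$ such that
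\[
|V_n|\ge\Lambda^{-C_0}M^{-\alpha}|P|,\qquad\cx\widehat V_n\le\Lambda^{C_0}M,
\]
and every member of $\cc H_j$ splits at most $\Lambda^{C_0}$ of the $\widehat V_n$.
\end{lem}

\begin{proof}
The sets need not be disjoint or distinct. Choose them successively by $\Cut_j(\alpha)$. At step $n$ use the measure $\nu_n$ that gives $a$ the weight $2^e$, where $e$ is the number of earlier hulls split by $a$. Then $|\nu_{n+1}|\le(1+\Lambda^C/M)|\nu_n|$, so $|\nu_{M+1}|\le2^\Lambda\exp(\Lambda^C)$. Hence no $a$ splits more than $\Lambda+2\Lambda^C$ hulls.
\end{proof}

\section{The step \texorpdfstring{$\Cut_{j-1}(\alpha)\to\Cut_j(\alpha+2)$}{from level j-1 to level j}}\label{sec:crude}

We may assume $|\nu|=1$. For $a,b\in\cc H_j$ and $x\in P$ put
\[
E(x,a,b)=\{c\in\cc H_j:b(x)\subsetneq c(x)\subsetneq a(x)\}.
\]
Apply Lemma \ref{lem:sample} with $\tau=2^S$ to these sets and to $\cc H_j$ itself. Add $\emptyset$ and $\R^\ell$ to the sample $\cc R$, so that $|\cc R|\lesssim2^S$.

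For $x\in P$, let $a\in\cc R$ have the smallest fibre over $x$ among the members containing $x$. Let $b\in\cc R$ have the largest fibre among those not containing $x$. Then $\cc R$ misses $E(x,a,b)$, so $\nu(E(x,a,b))\le2^{-S}$. One pair $(a,b)$ serves all points of a set $P'\subset P$ with $|P'|\gtrsim2^{-2S}|P|$.

Define a measure $\nu'$ on $\cc H_{j-1}$ by placing, for each $c\in\cc H_j$, the mass $\nu(\{c\})$ on every constituent of $[a\le c]$ and of $[c\le b]$. Then $|\nu'|\le2\Lambda$. Apply $\Cut_{j-1}(\alpha)$ to $\nu'$ and the induced chain on $P'$. We obtain $V\subset\widehat V$ with $|V|\gtrsim2^{-(\alpha+2)S}|P|$. Put $Y=\widehat V\cap(a\setminus b)$, a region of complexity $\lesssim2^S$ containing $V$.

Fix $x\in V$. For all $c$ outside a set of measure $\lesssim2^{-S}$, we have $c\notin E(x,a,b)$, and neither $[a\le c]$ nor $[c\le b]$ splits $\widehat V$. For such $c$, one of these two sets contains $x$, and hence contains $\widehat V$. By \eqref{eq:order}, either $Y\subset c$ or $Y\cap c=\emptyset$. Thus $\nu(\Sp Y)\lesssim2^{-S}$, and $Y$ is the required hull. \qed

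\section{The step \texorpdfstring{$\Cut_j(\alpha)\to\Cut_j(\alpha-1/N)$}{lowering the exponent}}

\begin{prop}\label{prop:improve}
Let $j\ge1$ and $0<\eps<1/4$, and assume $\Cut_{j-1}(\ell+\eps)$. There is $N\in\mathbb N$ such that $\Cut_j(\alpha)$ implies $\Cut_j(\alpha-1/N)$ whenever
\begin{equation}\label{eq:range}
\frac{\ell+3\eps}{1-2\eps}\le\alpha\le\ell+3.
\end{equation}
\end{prop}

This implies Theorem \ref{thm:cut} by induction on $j$. Indeed, Section \ref{sec:crude} gives $\Cut_j(\ell+3)$. Finitely many applications of the proposition bring the exponent below $(\ell+3\eps)/(1-2\eps)$, and $\eps$ is arbitrary.

The rest of this section proves the proposition. Let $C_0$ be the constant of Lemma \ref{lem:reweight} for $\Cut_{j-1}(\ell+\eps)$, and put
\[
p=\lceil k/\eps\rceil,\quad J=\lceil3C_0/\eps\rceil,\quad K=J(k+2p+3),\quad g=4(\ell+4)JK,\quad N=K^g.
\]
These numbers depend neither on $\alpha$ nor on the constant in $\Cut_j(\alpha)$. The exponents hidden in $\lesssim$ may depend on all of these.

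Let $\cc T$ be a $\Lambda$-chain of length $S$ on $P$. We may assume that $\nu$ is a probability measure on $\cc H_j$. Put $v=\lfloor S/N\rfloor$ and $Q=2^v$.

\subsection{Two sequences of partitions}
Apply Lemma \ref{lem:continue} $N$ times, starting from $P$ with hull $\R^\ell$. We obtain successively finer partitions $\cc B_0=\{P\},\cc B_1,\dots,\cc B_N$ such that $\cc B_m$ refines $\cc T_{mv}$, and every $U\in\cc B_m$ has a hull $\widehat U$, with
\begin{equation}\label{eq:B}
|\cc B_m|\lesssim Q^{\alpha m},\qquad\cx\widehat U\lesssim Q,\qquad\nu(\Sp\widehat U)\lesssim Q^{-m}.
\end{equation}
Write $|\cc B_N|\le\Lambda^{C_1}Q^{\alpha N}$ with a constant $C_1\ge1$. If $Q<\Lambda^{C_1}$, then $2^S\lesssim1$, and $\Cut_j(\alpha)$ already gives the required conclusion. So we assume $Q\ge\Lambda^{C_1}$, and then
\begin{equation}\label{eq:size}
|\cc B_N|\le Q^{(\ell+4)N}.
\end{equation}

Let $\cc E$ consist of $\cc H_j$, the sets $\Sp U$ for all parts $U$ of all $\cc B_m$, and the sets $\Sp\{x,y\}$ for $x,y\in\R^\ell$. There are at most $|\Pi|^2$ sets of the last kind, so $\ln|\cc E|\lesssim1$. For $0\le n\le N$, let $\cc R_n$ be the union of the samples given by Lemma \ref{lem:sample} for $\tau=Q,Q^2,\dots,Q^n$. Then $\emptyset=\cc R_0\subset\cc R_1\subset\dots\subset\cc R_N$, and
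\begin{align}
&d(x,y)\le Q^{-n}&&\text{if $x,y\in\R^\ell$ lie in one atom of }\cc R_n,\label{eq:D1}\\
&|\cc R_n\cap E|\lesssim1+Q^n\nu(E)&&\text{for }E\in\cc E.\label{eq:D2}
\end{align}
Let $\cc D_n$ be the partition of $P$ by the atoms of $\cc R_n$.

\subsection{Choosing a range of scales}
Give $P$ the uniform probability measure, and let $H$ denote Shannon entropy in base $Q$. Recall the conditional mutual information of partitions,
\[
\MI(\cc U;\cc Z\mid\cc W)=H(\cc U\vee\cc W)+H(\cc Z\vee\cc W)-H(\cc U\vee\cc Z\vee\cc W)-H(\cc W)\ge0.
\]
For $0\le m,n<N$ put $w(m,n)=\MI(\cc B_{m+1};\cc D_{n+1}\mid\cc B_m\vee\cc D_n)$. By telescoping,
\begin{equation}\label{eq:rectangle}
\sum_{m_0\le m<m_1}\ \sum_{n_0\le n<n_1}w(m,n)=\MI(\cc B_{m_1};\cc D_{n_1}\mid\cc B_{m_0}\vee\cc D_{n_0}).
\end{equation}
In particular the total weight is at most $H(\cc B_N)$, which is at most $(\ell+4)N$ by \eqref{eq:size}.

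The $g$ bands $\{h<n-m\le Kh\}$, for $h=1,K,\dots,K^{g-1}$, are disjoint. Fix $h$ whose band has weight at most $(\ell+4)N/g$. Divide the range of $m$ into $N/(Kh)$ blocks of length $Kh$. Over some block $[i,i+Kh)$, the band has weight at most $(\ell+4)Kh/g=h/(4J)$. Note that $i+Kh\le N$. Put
\[
\Theta=Q^h,\qquad\cc Z=\cc B_i\vee\cc D_{i+Kh},\qquad\cc W_0=\cc B_i,
\]
and for $1\le m\le J$ put
\[
\cc U_m=\cc B_{i+mh},\qquad\cc W_m=\cc B_i\vee\cc D_{i+(m+1)h}.
\]
The partitions $\cc W_0,\dots,\cc W_J,\cc Z$ are successively finer. The rectangle $[i,i+mh)\times[i+(m+1)h,i+Kh)$ lies in the chosen part of the band. So by \eqref{eq:rectangle},
\begin{equation}\label{eq:gap}
\MI(\cc U_m;\cc Z\mid\cc W_m)\le\frac h{4J}\qquad(1\le m\le J).
\end{equation}

Write $\cc Z(x)$ for the part of $\cc Z$ containing $x$, and similarly for other partitions. Let $\rho_m(x)$ be the proportion of points $y\in\cc W_m(x)$ for which $\cc U_m(y)$ meets $\cc Z(x)$.

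The left side of \eqref{eq:gap} is the average over $x$ of the relative entropy of the distribution of $\cc U_m$ on $\cc Z(x)$ with respect to its distribution on $\cc W_m(x)$. The support of the first distribution has mass $\rho_m(x)$ under the second. By Jensen's inequality the relative entropy is therefore at least $\log_Q(1/\rho_m(x))$. By Markov's inequality, $\rho_m(x)<1/\Theta$ holds for at most a fraction $1/(4J)$ of the points.

Thus at least three quarters of the points satisfy $\rho_m(x)\ge1/\Theta$ for all $m$. Choose $U\in\cc B_i$ containing the largest number of such points, and let $P'$ be the set of these points in $U$. By \eqref{eq:B},
\begin{equation}\label{eq:Pprime}
|P'|\gtrsim Q^{-\alpha i}|P|.
\end{equation}

\subsection{Cores and a new chain}

\begin{lem}\label{lem:core}
Let $0\le m\le J$, and let $W\in\cc W_m$ meet $P'$. There is a subset $W^*\subset W$, called the core of $W$, such that:
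\begin{enumerate}
\item $\cc Z(x)$ meets $W^*$ for every $x\in W\cap P'$;
\item $\nu(\Sp W^*)\lesssim Q^{-i}\Theta^{1-m}$;
\item $|\cc R_{i+(m'+1)h}\cap\Sp W^*|\lesssim\Theta^{m'-m+2}$ for $m\le m'\le J$.
\end{enumerate}
\end{lem}

\begin{proof}
For $m=0$ take $W^*=W=U$, and use \eqref{eq:B} and \eqref{eq:D2}. Let $m\ge1$. For each $x\in W\cap P'$, the points $y\in W$ such that $\cc U_m(y)$ meets $\cc Z(x)$ form a proportion at least $1/\Theta$ of $W$. By Lemma \ref{lem:sample} for the uniform measure on $W$, some $F\subset W$ with $|F|\lesssim\Theta$ meets all these sets. Put
\[
W^*=W\cap\bigcup_{y\in F}\cc U_m(y).
\]
Then (1) holds, because $\cc Z(x)\subset W$.

Fix $y_0\in F$. A half-space that splits $W^*$ splits one of the sets $\cc U_m(y)$ or $\{y_0,y\}$ with $y\in F$. By \eqref{eq:B} and \eqref{eq:D1}, $\Sp W^*$ is thus covered by $\lesssim\Theta$ members of $\cc E$, each of measure $\lesssim Q^{-i}\Theta^{-m}$. This gives (2), and (3) follows from \eqref{eq:D2}.
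\end{proof}

Put $S'=Jhv$ and $M=2^{S'}=\Theta^J$. Note that $iv+S'\le S$. For $0\le s\le S'$, let $\cc T'_s$ be the restriction to $P'$ of
\[
\cc T_{iv+s}\vee\cc W_{\lfloor s/(hv)\rfloor}.
\]

\begin{lem}\label{lem:newchain}
$\cc T'$ is a $\Lambda'$-chain on $P'$, for some $\Lambda'$ with $\Lambda\le\Lambda'\lesssim\Theta^3$.
\end{lem}

\begin{proof}
Since $P'\subset U$, we have $\cc T'_0=\{P'\}$. Let $s\le s'$, and put $m=\lfloor s/(hv)\rfloor$ and $m'=\lfloor s'/(hv)\rfloor$. Consider a part $T\cap W\cap P'$ of $\cc T'_s$, where $T\in\cc T_{iv+s}$ and $W\in\cc W_m$. The parts of $\cc T_{iv+s'}$ inside $T$ are separated by at most $\Lambda2^{s'-s}$ members of $\cc H$.

Suppose $x,y\in W\cap P'$ lie in different parts of $\cc W_{m'}$. Then some $a\in\cc R_{i+(m'+1)h}$ separates them. This $a$ splits neither $\cc Z(x)$ nor $\cc Z(y)$, and both sets meet $W^*$. So $a$ splits $W^*$. By Lemma \ref{lem:core}(3), the number of such $a$ is $\lesssim\Theta^{m'-m+2}\le\Theta^32^{s'-s}$.
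\end{proof}

\subsection{Passing to the lower level}
By the choice of $J$ we have $\Theta\le M^\eps$ and $(\Lambda')^{C_0}\lesssim M^\eps$. Regard $\cc H$ as a $(\Lamb da',k)$-scaffold, and apply Lemma \ref{lem:reweight} for $\Cut_{j-1}(\ell+\eps)$ to $\cc T'$. We obtain sets $V_1,\dots,V_M$, each in a part of $\cc T'_{S'}$, and hulls with
\begin{equation}\label{eq:Vn}
|V_n|\gtrsim M^{-\ell-2\eps}|P'|,\qquad\cx\widehat V_n\lesssim M^2\le\Theta^K\le2^S.
\end{equation}
By (S1), there is $L\lesssim M^\eps$, $L\ge1$, such that every $[a\le b]$ with $a,b\in\cc H_j$ splits at most $L$ of these hulls.

Let $W_n$ be the part of $\cc W_J$ containing $V_n$. Let $Z_n\subset\R^\ell$ be the union of the atoms of $\cc R_{i+Kh}$ that meet $W_n^*$, and put
\[
Y_n=\widehat U\cap\widehat V_n\cap Z_n.
\]
By Lemma \ref{lem:core}(1), $V_n\subset Y_n$. By \eqref{eq:D2}, $\cx Z_n\lesssim Q^N\le2^S$, so $\cx Y_n\lesssim2^S$. By \eqref{eq:D1}, every point of $Y_n$ is within distance $\beta=Q^{-i}\Theta^{-K}$ of a point of $W_n^*$.

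Apply Lemma \ref{lem:contact} to the sets $Y_n$ and $Y_n^*=W_n^*$, and to the restriction of $\nu$ to $\Sp\widehat U$. This measure has mass $\lesssim Q^{-i}$, and $\Sp Y_n\subset\Sp\widehat U$. The remaining quantities in that lemma satisfy
\[
G\lesssim M^\eps,\qquad\sum_n\nu(\Sp W_n^*)\lesssim Q^{-i}\Theta\le Q^{-i}M^\eps,\qquad M^{k+2p+3}\beta=Q^{-i}.
\]
Hence $\sum_n\nu(\Sp Y_n)\lesssim Q^{-i}M^{2\eps}$. Put $s=iv+\lfloor(1-2\eps)S'\rfloor$. Then for some $n$,
\[
\nu(\Sp Y_n)\lesssim Q^{-i}M^{2\eps-1}\le2^{-s}.
\]

\subsection{End of the proof}
The set $V_n$ lies in a part of $\cc T_s$. Apply Lemma \ref{lem:continue} to $V_n\subset Y_n$ with $s'=S$, and let $V$ be the largest of the resulting sets. It lies in a part of $\cc T_S$, and its hull satisfies $\cx\widehat V\lesssim2^S$ and $\nu(\Sp\widehat V)\lesssim2^{-S}$. By \eqref{eq:Pprime}, \eqref{eq:Vn} and \eqref{eq:range},
\[
\frac{|V|}{|P|}\gtrsim2^{-\alpha(S-s)}Q^{-\alpha i}M^{-\ell-2\eps}\gtrsim2^{-\alpha S}M^{\alpha(1-2\eps)-\ell-2\eps}\ge2^{-\alpha S}M^\eps.
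\]
Since $M^\eps\ge Q\ge2^{S/N-1}$, this proves $\Cut_j(\alpha-1/N)$. Proposition \ref{prop:improve} and Theorem \ref{thm:cut} follow. \qed

\section{Proofs of the main results}

\subsection{Domination}
To treat sets and functions together we use the following notion.

\begin{defn}
A \emph{domination of rank $t$} on a finite set $A$ assigns a set $\Dom(a;B)\subset\R^\ell$ to every $a\in A$ and every $B\subset A$ with $1\le|B|\le t$, subject to two conditions.
\begin{enumerate}
\item If $B\subset B'$ then $\Dom(a;B)\subset\Dom(a;B')$.
\item For every $x\in\R^\ell$ and every nonempty $A'\subset A$ there is $B\subset A'$ such that $x\in\Dom(a;B)$ for all $a\in A'$.
\end{enumerate}
A subset $A''\subset A'$ \emph{controls $A'$ on $Y$} if for every $a\in A'\setminus A''$ there is $B\subset A''$ with $Y\subset\Dom(a;B)$.
\end{defn}

\begin{thm}\label{thm:domination}
Given $\ell,k,t$ and $\eps>0$, there are $C$ and $n$ with the following property. Let $\cc H$ be a $(\Lambda,k)$-scaffold and let $|A|=q$. Suppose we are given sets $X_a$ for $a\in A$, and a domination of rank $t$ on $A$. Assume that each $X_a$ and each $\Dom(a;B)$ is a Boolean combination of at most $\Lambda$ members of $\cc H_\ell$, and that the sets $\Dom(a;B)$ have at most $\Lambda M^k$ traces on any $M$ points.

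Then $\R^\ell$ is a disjoint union of at most $\Lambda^Cq^{\ell+\eps}$ prisms $\Delta$, each split by no $X_a$. For each $\Delta$ there are sets $A=A_0\supset A_1\supset\dots\supset A_{n+1}$ such that $|A_{n+1}|\le t$ and every $A_{m+1}$ controls $A_m$ on $\Delta$.
\end{thm}

We may assume $\eps<1$. Put $p=\lceil k/\eps\rceil$ and $\kappa=pt(t+1)+2$.

\begin{lem}\label{lem:round}
In this setting let $M$ be a power of two, and let $P\subset\Pi$ and $A'\subset A$ be nonempty. There are a region $Y$ and a set $A''\subset A'$ with
\[
|Y\cap P|\gtrsim M^{-\ell-\eps}|P|,\qquad\cx Y\lesssim M,\qquad|A''|\lesssim M^{\eps-1}|A'|+M^\kappa,
\]
such that $A''$ controls $A'$ on $Y$ and contains every $a\in A'$ for which $X_a$ splits $Y$.
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:reweight} for $\Cut_\ell(\ell+\eps)$ to the trivial chain. We get regions $Y_1,\dots,Y_M$ satisfying the first two inequalities, and a number $1\le L\lesssim1$ such that each $X_a$ and each $\Dom(a;B)$ splits at most $L$ of them. Choose $y_i\in Y_i$.

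Given $F\subset A'$ and $a\in A'$, let $T(a)$ be the set of $i$ for which no $B\subset F$ satisfies $Y_i\subset\Dom(a;B)$. Choose $F$ to minimize
\[
\sum_{a\in A'}|T(a)|+\gamma|F|,\qquad\text{where }\gamma=\frac{|A'|}{t(t+1)M^{\kappa-1}}.
\]
Comparison with $F=\emptyset$ gives $|F|\le t(t+1)M^\kappa$.

Let $G\lesssim M^\eps$ be as in Lemma \ref{lem:signature}, and call $a$ heavy if $|T(a)|\ge GL$. We claim that at most $|A'|/M$ elements are heavy. Suppose otherwise. For a $t$-tuple $\mathbf b$ with set of entries $B$, put $\Gamma(a;\mathbf b)=\{i:y_i\in\Dom(a;B)\}$. Condition \eqref{eq:exchange} holds: apply property (2) of a domination to $y_i$ and $\{a_0,\dots,a_t\}$, choose an index not needed to list the resulting set $B$, and use property (1).

Apply Lemma \ref{lem:signature} to the uniform measure on the heavy elements. By averaging, there is one $\mathbf b$ such that $|\Gamma(a;\mathbf b)\cap T(a)|>L$ for more than
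\[
\frac{|A'|}M\cdot\frac{M^{2-\kappa}}{t+1}=t\gamma
\]
elements $a$. For each such $a$, some $i\in T(a)$ has $Y_i\subset\Dom(a;B)$, since this set splits at most $L$ of the $Y_i$. So adding $B$ to $F$ lowers $\sum|T(a)|$ by more than $t\gamma$. This contradicts minimality and proves the claim.

It follows that $\sum|T(a)|\le(GL+1)|A'|$. Averaging over $i$, we find an index for which $Y=Y_i$ and
\[
A''=F\cup\{a\in A':i\in T(a)\}\cup\{a\in A':X_a\text{ splits }Y_i\}
\]
have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domination}]
Put $\kappa'=c_\ell(\ell+2+\kappa(t+1))$ and $n=\lceil\kappa'/\eps\rceil$. Let $M$ be the least power of two with $M^{(1-\eps)n}\ge q$. We subdivide $\R^\ell$ in $n$ rounds. Each region carries an active subset of $A$, which initially is $A$.

Let $Z$ be a nonempty region with active set $A'$. Apply Lemma \ref{lem:round} repeatedly to the points of $Z\cap\Pi$ not yet covered. Since $\ln|\Pi|\lesssim1$, this covers $Z$ by $\lesssim M^{\ell+\eps}$ regions $Y^1,Y^2,\dots$. Replace $Z$ by the nonempty sets $Z\cap Y^i\setminus\bigcup_{i'<i}Y^{i'}$, each with the active set $A''$ belonging to $Y^i$. The complexity increases by $\lesssim M^{\ell+2}$.

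After $n$ rounds there are $\lesssim M^{(\ell+\eps)n}$ regions, of complexity $\lesssim M^{\ell+2}$. Each comes with its successive active sets $A_0\supset\dots\supset A_n$, where
\[
|A_n|\lesssim M^{(\eps-1)n}q+M^\kappa\lesssim M^\kappa,
\]
and it is split by no $X_a$ with $a\notin A_n$. By Lemma \ref{lem:prisms}, the region is a disjoint union of $\lesssim M^{\kappa'}$ prisms split by none of the sets $X_a$ and $\Dom(a;B)$ with $a\in A_n$, $B\subset A_n$. For such a prism, let $A_{n+1}$ be the set $B$ given by property (2) of a domination for $A_n$ and any one point of the prism.

The total number of prisms is $\lesssim M^{(\ell+2\eps)n}\lesssim q^{(\ell+2\eps)/(1-\eps)}$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Proof of Theorems \ref{thm:cells} and \ref{thm:sharp}(1)}
We treat both settings at once. In the general setting, call a set \emph{simple} if it belongs to a definable family depending only on the given families (and on $r$, when present). Call a number \emph{bounded} if it is bounded in terms of the same data. In the sharp setting, simple means of format $O_{\cc F}(1)$ and degree $\poly_{\cc F}(D)$, and bounded means $\poly_{\cc F}(D)$, again allowing dependence on $r$ when present.

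Decompose $X$ into a bounded number of simple cells. It suffices to treat one such cell $Z$, and we may assume that it has dimension $\mu\ge1$. A coordinate projection $\pi$ maps $Z$ homeomorphically onto an open subset of $\R^\mu$.

Apply Lemma \ref{lem:definable} in $\R^\mu$ to the sets $\pi(Z)$ and $\pi(X_i\cap Z)$. Then apply Theorem \ref{thm:domination} to these sets, with the domination of rank one given by $\Dom\equiv\R^\mu$. For each prism $\Delta\subset\pi(Z)$, the set $Z\cap\pi^{-1}(\Delta)$ is simple and is split by no $X_i$. It is a disjoint union of a bounded number of simple cells.

The number of prisms is at most $(\Lambda_0\log_2(2q+2))^C(q+1)^{\mu+\eps}$ with $C=O_{\mu,k,\eps}(1)$. The logarithm is absorbed by enlarging $\eps$. The three cases of Lemma \ref{lem:definable} give the three stated forms of the constant. \qed

\subsection{Proof of Theorems \ref{thm:param} and \ref{thm:sharp}(2)}
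We use induction on $\mu$, the case $\mu=0$ being clear. As above, it suffices to treat a cell $Z$ of dimension $\mu$, with its projection $\pi$. For $a\in A=[q]$ put $g_a=f_a\circ(\pi|_Z)^{-1}$, and let $O_a$ be the set of points of $\pi(Z)$ near which $g_a$ is $C^r$.

The set $\Sigma_a=Z\setminus\pi^{-1}(O_a)$ is simple, and it has dimension less than $\mu$ by $C^r$ cell decomposition. By induction, $(\Sigma_a;f_1,\dots,f_q)$ has an $r$-parametrization of size $O(q^{\mu-1+\eps})$. Together these account for $O(q^{\mu+\eps})$ maps. It remains to cover the points of $Z$ over $\bigcap_aO_a$.

Let $t=\binom{\mu+r}r$. For $x\in O_a$, let $v_a(x)\in\R^t$ be the vector of partial derivatives of $g_a$ of order at most $r$. For other $x$ put $v_a(x)=0$. Define
\[
\Dom(a;B)=\Big\{x\in\R^\mu:v_a(x)=\sum_{b\in B}c_bv_b(x)\text{ for some }c_b\in[-1,1]\Big\}.
\]
This is a domination of rank $t$. For property (2), choose among the vectors $v_a(x)$, $a\in A'$, a basis of their span of maximal volume, and use Cramer's rule. If the span is zero, any singleton will do.

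The sets $O_a$ and $\Dom(a;B)$ are simple, and there are $(2q)^{O_t(1)}$ of them. If the $f_a$ belong to one family, then these sets belong to one family whose total space is simple. Apply Lemma \ref{lem:definable} and Theorem \ref{thm:domination} with $X_a=O_a$. Then $\bigcap_aO_a$ is a union of $O(q^{\mu+\eps})$ prisms.

Fix such a prism $\Delta$. By the control property, for every $a\in A$ and $x\in\Delta$ we can write
\begin{equation}\label{eq:combination}
v_a(x)=\sum_{b\in A_{n+1}}c_bv_b(x),\qquad\sum_b|c_b|\le t^{n+1}.
\end{equation}
The set $Z\cap\pi^{-1}(\Delta)$ is simple and $|A_{n+1}|\le t$. By Theorem \ref{thm:BN} or Theorem \ref{thm:NZ}, the tuple $(Z\cap\pi^{-1}(\Delta);(f_b)_{b\in A_{n+1}})$ has an $r$-parametrization of bounded size. In the sharp setting its maps are simple.

Let $\phi$ be one of these maps. For every $a$, the function $f_a\circ\phi=g_a\circ(\pi\circ\phi)$ is $C^r$. By the chain rule, each of its derivatives of order at most $r$ at a point $u$ is a linear function of $v_a(\pi\phi(u))$, with coefficients independent of $a$. So \eqref{eq:combination} gives
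\[
|\partial^\gamma(f_a\circ\phi)|\le t^{n+1}\gamma!\qquad(|\gamma|\le r).
\]
Subdivide the domain of $\phi$ by a grid of mesh $t^{-(n+1)}$, including the faces of lower dimension, and rescale each piece to a basic cell. This multiplies the number of maps by $O_{\ell,k,r,\eps}(1)$, keeps them cellular, and turns all the compositions into $r$-maps. The dependence of the constant on $D$ again follows from Lemma \ref{lem:definable}. \qed

\section{Proofs of the applications}

\begin{proof}[Proof of Corollary \ref{cor:cutting}]
Add $\R^\ell$ to the family, and let $\cc C$ be given by Theorem \ref{thm:cells}. The relation ``$X_i$ splits $\Delta$'' is definable. Hence the sets $\{i:X_i\text{ splits }\Delta\}$, for $\Delta\in\cc C$, form a system of bounded VC dimension. By the $\eps$-net theorem \cite{HW}, some set of $O(s\log2s)$ indices meets every set of this system with more than $q/s$ elements. Apply Theorem \ref{thm:cells} to the corresponding $X_i$, with $X=\R^\ell$.
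\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:incidence}]
We use \cite[Theorem 2.1]{FPSSZ}, which states the following. Let a $K_{u,u}$-free bipartite graph have parts of sizes $m'$ and $n'$, and suppose the neighborhoods of the vertices of the second part have $O(z^{d_2})$ traces on any $z$ vertices of the first. Then the number of edges is
\begin{equation}\label{eq:base}
O\big(m'(n')^{1-1/d_2}+n'\big).
\end{equation}
By \eqref{eq:density} in $\R^{d_2}$, this applies to all induced subgraphs of our graph.

Fix $\alpha>d_1$. Corollary \ref{cor:cutting}, applied to the $n$ fibres $E_y\subset\R^{d_1}$ with $y\in P_2$, gives at most $C_2s^\alpha$ cells for each $s\ge1$. Define $s>0$ by $C_2u\,s^\alpha(n/s)^{1/d_2}=m$. If $s<1$, then $m=O(n^{1/d_2})$, and \eqref{eq:base} gives $O(n)$ edges.

Otherwise use the decomposition with parameter $s'=\min(s,n)$. Some cell contains $m'\ge u(n/s')^{1/d_2}\ge u$ points of $P_1$. Fewer than $u$ of the fibres contain this cell, and at most $n/s'$ split it. By \eqref{eq:base}, one of these points has degree
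\[
O\big((n/s')^{1-1/d_2}\big)=O\big(1+(n^\alpha/m)^\theta\big),\qquad\theta=\frac{d_2-1}{\alpha d_2-1}<1.
\]
Delete this point and repeat. Summing, the number of edges is $O(m^{1-\theta}n^{\alpha\theta}+m+n)$. The exponent $\alpha\theta$ decreases with $\alpha$, so taking $\alpha$ close to $d_1$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:overlay}]
Denote the functions by $g_a$, $a\in A$. If $a\in B$, put $\Dom(a;B)=\R^\ell$. Otherwise let $\Dom(a;B)$ be the set of $x$ such that $g_b(x)<g_a(x)$ for some $b\in B$ in the same collection as $a$. This is a domination of rank $su$: for property (2), let $B$ consist of the minimizers at $x$ among the members of $A'$ in each collection.

The sets $\Dom(a;B)$ belong to a fixed definable family. Apply Lemma \ref{lem:definable} and Theorem \ref{thm:domination}, with $X_a=\R^\ell$. On each prism, a function with index outside $A_{n+1}$ is at every point strictly above another function of its collection. So only the at most $su$ functions indexed by $A_{n+1}$ attain an envelope there. Decomposing the prism compatibly with the comparisons among these functions takes a bounded number of cells from a fixed definable family.
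\end{proof}

\end{document}
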